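\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
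\newcommand{\bl}{\mathrm{bl}}
\newcommand{\app}{\mathrm{app}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\p}{\partial}
\newcommand{\ba}{\mathbf{a}}

\begin{document}

\title{Order one instability of Prandtl's boundary layers\\ without inflection point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Grenier and Nguyen proved that perturbations of size $\nu^N$ can move a monotonic, Rayleigh stable Prandtl layer by $\nu^{1/4+\epsilon}$ in $L^\infty$. Later work of Bian and Grenier reaches $\nu^{1/8+\epsilon}$. At $\nu^{1/8}$ the viscous instability becomes nonlinear, and it was expected to saturate. We construct waves which keep growing. For every profile which is linear near the wall, concave profiles included, a force of size $\nu^N$ in $H^s$ produces a deviation of \emph{order one} in $L^\infty$, in a time which vanishes with $\nu$. For general positive profiles with nonzero wall shear we reach $\nu^{1/8-\kappa}$, with an absolute constant $\kappa>0$. No analyticity and no spectral assumption is needed.
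\end{abstract}

\section{Introduction}

We study an incompressible fluid of small viscosity $\nu$ in the half plane $\Omega=\TT\times\RR_+$, governed by
\begin{equation}\label{NS}
\p_tu^\nu+(u^\nu\cdot\nabla)u^\nu+\nabla p^\nu=\nu\Delta u^\nu+f^\nu,\qquad \nabla\cdot u^\nu=0,\qquad u^\nu|_{y=0}=0 .
\end{equation}
A solution $u^0$ of the Euler equations slips along the wall. Prandtl's theory repairs this by a corrector of size one and thickness $\sqrt\nu$, and predicts that
\begin{equation}\label{Ansatz}
u^\nu(t,x,y)=u^0(t,x,y)+u_P\big(t,x,y/\sqrt\nu\big)+o(1)_{L^\infty}.
\end{equation}
The prediction is correct for analytic data \cite{SC}, for vorticity initially away from the wall \cite{Mae}, and for Gevrey perturbations of concave shear layers \cite{GMM}. In Sobolev spaces, the equation for $u_P$ is well posed near monotonic profiles \cite{AWXY,MW}, but \eqref{Ansatz} is threatened by instabilities of high frequency. For shear layers they come in two types.

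\begin{itemize}
\item If the profile is unstable for Rayleigh's equation, perturbations grow like $e^{Ct/\sqrt\nu}$. Grenier \cite{Gr} deduced a nonlinear instability, and Grenier and Nguyen \cite{GN1} showed that it reaches order one. Thus \eqref{Ansatz} fails. This requires an inflection point.

\item If the profile is Rayleigh stable, there remain the viscous Tollmien--Schlichting waves \cite{GGN,CWZ}, which grow like $e^{Ct/\nu^{1/4}}$. For analytic monotonic profiles, under a spectral assumption and with a force of size $\nu^N$, Grenier and Nguyen \cite[Theorem 1.1]{GN2} obtained a deviation $\nu^{1/4+\epsilon}$. For a layer of unit thickness and viscosity $\varepsilon$, Bian and Grenier \cite[Theorem 1.1]{BG2} obtained $\varepsilon^{1/4+\epsilon}$, also with a force. Since $\varepsilon=\sqrt\nu$, this means $\nu^{1/8+\epsilon}$ here, which is the best bound known to us. In \cite{BG1} they conjectured, from computations on the exponential profile, that the growth stops at $\varepsilon^{1/4}$, and they recorded order one instability as an open question. Small travelling waves near the marginal stability curve are studied in \cite{BGI,BDG}.
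\end{itemize}

The results of the second type do not contradict \eqref{Ansatz}, because the deviation tends to zero. We prove two statements.
\begin{itemize}
\item If the profile is linear near the wall, the deviation reaches order one. So \eqref{Ansatz} fails at leading order for some monotonic concave layers.
\item For general profiles the deviation exceeds the threshold $\nu^{1/8}$ by a power of $\nu$.
\end{itemize}

Earlier constructions use wave numbers $\alpha\sim\nu^{1/8}$, in units of the layer thickness. We take $\alpha\gg\nu^{1/8}$. The wave is then an almost steady solution of the Euler equations in a moving frame, and a thin Stokes layer at the wall slowly amplifies it. The nonlinearity mainly changes its shape and speed, and hardly its growth rate, until the amplitude is comparable to $\alpha$. This picture comes from the formal asymptotics of Zhuk and Ryzhov \cite{ZR} and of Smith and Burggraf \cite{SB}. The obstacle is the critical layer, where the wave speed equals the flow speed. It is harmless if the vorticity is constant there. Otherwise it is a nonlinear critical layer in the sense of Benney and Bergeron \cite{BB}; see Goldstein and Durbin \cite{GD} for its effect on these waves.

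To make this rigorous we do not expand in powers of the amplitude. We treat the speed and the growth rate as unknowns, use coordinates which follow the fluid away from the critical layer, and measure the even and odd parts of the wave in different norms. The critical layer is handled as a passive scalar.

Section \ref{sec-lin} contains the linear theory, Section \ref{sec-app} the approximate solutions, and Section \ref{sec-non} the proof of the main results. The elliptic estimates are proved in the appendix.

\subsection{Boundary layer profiles}

A \emph{profile} is a function $U\in C^3([0,\infty))$ such that, for some $U_+>0$ and $\beta_0>0$,
\begin{equation}\label{H}
U(0)=0,\quad U'(0)>0,\quad U>0\ \text{on}\ (0,\infty),\quad |\p_Z^j(U-U_+)|\le Ce^{-\beta_0Z}\quad(j\le3).
\end{equation}
This covers the profiles to which the proof in \cite{GN2} applies. Let $U_\bl(t,Z)$ solve $\p_tU_\bl=\p_Z^2U_\bl$ with $U_\bl(t,0)=0$ and $U_\bl(0,\cdot)=U$. We also write $U_\bl$ for the field $(U_\bl(t,y/\sqrt\nu),0)$, which solves both Prandtl's equations and \eqref{NS} with no force. Its vorticity is $\omega_\bl$.

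\subsection{Main results}

In both theorems $u^\nu$ is the solution of \eqref{NS} with $u^\nu(0)=U_\bl(0)$, and $\omega^\nu$ is its vorticity.

\begin{theorem}[Order one instability]\label{th1}
Let $U$ be a profile with $U''=0$ on some interval $[0,Z_0]$, $Z_0>0$, and let $T^\nu=3\nu^{1/4}\log^2\nu$. There is $\delta>0$, depending only on $U$, with the following property. For all $s,N$ and all small enough $\nu$, there is a force such that
\begin{equation}\label{force}
\sup_{0\le t\le T^\nu}\|f^\nu(t)\|_{H^s}\le\nu^N,
\end{equation}
while
$$
\|(u^\nu-U_\bl)(T^\nu)\|_{L^\infty}\ge\delta,\qquad \|(\omega^\nu-\omega_\bl)(T^\nu)\|_{L^\infty}\ge\delta\nu^{-3/4}.
$$
Moreover $\|(u^\nu-U_\bl)(T^\nu)\|_{L^p}\ge\delta\nu^{1/(2p)}$ for $1\le p<\infty$.
\end{theorem}

In every $L^p$, the deviation thus has the size of Prandtl's corrector itself. The theorem applies to a $C^1$ dense set of concave profiles, and these are Rayleigh stable.

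\begin{theorem}[General profiles]\label{th2}
There is an absolute constant $\kappa>0$ with the following property. For every profile $U$, all $s,N$ and all small enough $\nu$, there are times $T^\nu\to0$ and forces satisfying \eqref{force} such that
$$
\|(u^\nu-U_\bl)(T^\nu)\|_{L^\infty}\ge\nu^{1/8-\kappa},\qquad \|(\omega^\nu-\omega_\bl)(T^\nu)\|_{L^\infty}\ge\nu^{-1/2-\kappa}.
$$
If $U''(Z)=O(Z^j)$ as $Z\to0$ for every $j$, then $\nu^{1/8-\kappa}$ may be replaced by $\nu^\epsilon$, for any $\epsilon>0$.
\end{theorem}

The last statement includes strictly concave profiles. One would like order one instability for every profile, and \emph{we do not prove this}. Our constant $\kappa$ is small and has not been optimized. As in \cite[Theorem 1.1]{GN2} and \cite{BG2}, we do not remove the small force. We do not consider layers kept stationary by a force of order one.

\subsection{Boundary layer variables and norms}\label{sec-norms}

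A change of units, which only affects the period of $\TT$, gives $U'(0)=U_+=1$. For a wave number $\alpha$, put
$$
\eta=\nu^{1/8}/\alpha,\qquad T=\log^2\nu,\qquad L=\log(1/\alpha),\qquad\Theta=L^{20}.
$$
We use two regimes. In the table, $\alpha r_0$ is the final amplitude and $n_1$ is a frequency cutoff.
\begin{center}
\begin{tabular}{c|cccc}
&$\alpha$&$r_0$&$T^\nu$&$n_1$\\ \hline
A&$\asymp\alpha_0$, or $\asymp\nu^{\epsilon/3}$&$\alpha$&$3\nu^{1/4}T$&$\eta^{-1/2}$\\
B&$\asymp\eta^P$&$\eta^{9/10}$&$\alpha^2$&$\eta^{-5}$
\end{tabular}
\end{center}
Regime A is used for Theorem \ref{th1}, with $\alpha_0$ a small constant, and for the last part of Theorem \ref{th2}, with $\epsilon<1/8$. Regime B is used for general profiles, and $P\ge6$ is an absolute constant fixed in Lemma \ref{lem-iter}. We adjust $\alpha$, within a factor $2$, so that $\alpha x/\sqrt\nu$ is defined modulo $2\pi$.

Constants $C$ depend only on $U$, and \emph{exponents} denoted by $C$ are absolute. Constants $C_j$ may depend on an order of differentiation. The smallness required of $\nu$ may depend on everything. We write $o(1)$ for a quantity bounded by $CL^C(\alpha+r_0+\eta)^{1/C}$. It is smaller than any given power of $1/L$ once $\alpha_0$ and $\nu$ are small.

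Given a wave speed $c(\tau)$, set
$$
\tau=\frac{t-T^\nu}{\nu^{1/4}},\quad \theta=\frac{\alpha x}{\sqrt\nu}-\frac1{\eta^2}\int_0^\tau c,\quad Y=\frac y{\alpha\sqrt\nu},\quad u^\nu=\big(\alpha(c+\Psi_Y),-\alpha^3\Psi_\theta\big).
$$
With $\p_X=\alpha^2\p_\theta$ and $\Delta=\p_X^2+\p_Y^2$, the vorticity is $\nu^{-1/2}\Delta\Psi$. The unforced equations become
\begin{equation}\label{scaled}
\cT\Delta\Psi=0,\qquad \cT=\eta^2\p_\tau+\Psi_Y\p_\theta-\Psi_\theta\p_Y-\eta^4\Delta,
\end{equation}
with $\Psi=0$ and $\Psi_Y=-c$ at $Y=0$. Our unknowns will be functions of $\tau\in\RR$, of $\theta$, and of a vertical coordinate $z$ close to $Y$. We expand them as
$$
f=\sum_{n\ge0}\int e^{i\sigma\tau}\big(\hat f_n^+(\sigma,z)\cos n\theta+\hat f_n^-(\sigma,z)\sin n\theta\big)\,d\sigma ,
$$
where $d\sigma$ is Lebesgue measure plus a unit atom at $0$. Given norms $|\cdot|_\cB$ on functions of $z$, which may depend on $(\sigma,n,\pm)$, and an integer $m$, we define
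\begin{equation}\label{norm}
\|f\|_\cB=\sum_{j\le m}\frac1{j!}\sum_{n,\pm}\Big(1+\frac nK\Big)^{m-j}\int\Big|\big[(\rho\p_\tau)^jf\big]\widehat{\ }_n^{\,\pm}(\sigma)\Big|_\cB\,d\sigma .
\end{equation}
Two choices of scales will occur.
\begin{itemize}
\item[(S1)] $\rho=1/K=\eta^{1/100}$.
\item[(S2)] In regime B only: $K=\eta^{-4}$, and $\rho(\tau)$ satisfies $\eta^{7/4}/C\le\rho\le\eta^{13/10}$, $|\rho^{(j)}|\le C_j\rho$, and $\rho=\eta^{13/10}$ for $|\tau|\ge2T$.
\end{itemize}
The weights in \eqref{norm} are submultiplicative. By Leibniz's rule, a product estimate for the norms $|\cdot|$ therefore passes to the norms $\|\cdot\|$ with the same constant, whatever $m$ is.

\paragraph{Truncated derivatives.} Fix a smooth odd function $h_0$, concave on $\RR_+$, with $h_0(s)=s$ on $[0,1/2]$ and $h_0=1$ on $[2,\infty)$. Let
$$
\sigma^\flat=\eta^{-9/5}h_0(\eta^{9/5}\sigma),\qquad n^\flat=\min(n,n_1),\qquad k=\alpha^2n^\flat\le\eta^{-1/2}.
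$$
We write $D$ for the multiplier $i\sigma^\flat$, and $\p_\theta^\flat$ for $\p_\theta$ with $n$ replaced by $n^\flat$. Both scales lie well below the cutoffs. Hence, if $\|f\|_\cB\le\nu^{-C}$, then
\begin{equation}\label{filter}
(\p_\tau-D)f,\quad(\p_\theta-\p_\theta^\flat)f\quad=\quad O\big(\eta^{m/30}\nu^{-C}\big),
\end{equation}
and the same holds for any fixed number of their derivatives in $(\tau,\theta)$.

Suppose that a multiplier $A(\sigma,n)$ is bounded by $C_*$ between two families of norms $|\cdot|$, and that $|\p_\sigma^jA|\le C_jL^{C_j}(1+|\sigma|)^{-j}$. Then it is bounded by $C_*+\eta^{1/200}$ for the norms \eqref{norm}. Indeed, $[\rho\p_\tau,A]$ has kernel $i\sigma'\hat\rho(\sigma-\sigma')(A(\sigma')-A(\sigma))$. By induction, the kernel of the $j$-th commutator is a symbol of order $0$ in $\sigma'$, rapidly decaying in $\sigma-\sigma'$, of size $C_jL^{C_j}(T\sup\rho)^j$. All the multipliers below are built from $\sigma^\flat$ and are of this type. It is therefore enough to estimate them at a fixed frequency.

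\paragraph{Weights.} Let $\bar z=\min(z,1)$ and $w=\min(1+z_+,1/\alpha)$. Put
$$
\lambda=\begin{cases}\Theta(1+|\sigma^\flat|)&\text{on cosines},\\ \eta^{-2}&\text{on sines},\end{cases}\qquad
M^2=\frac{1+|\sigma^\flat|}{\eta^2}+\frac{n^\flat}{\eta^4},\qquad \varpi=(1+\lambda\bar z)e^{\alpha^5z}.
$$
Then $\Theta\le\lambda\le\min(M,\eta^{-2})$. The weight $\lambda$ expresses that, away from the wall, the wave is even in $\theta$ up to $O(\eta^2)$. We use the norms
$$
|a|_\cA=|a|\ \text{ for scalars},\qquad |a|_\cC=\sup_z(1+\lambda\bar z)|a|,\qquad |f|_\cF=\int_0^\infty\varpi w|f|\,dz .
$$
In a product, the value of $\lambda$ is at most the sum of its values for the factors. Thus
\begin{equation}\label{alg}
\|ab\|_\cC\le\|a\|_\cC\|b\|_\cC,\qquad\|af\|_\cF\le\|a\|_\cC\|f\|_\cF,\qquad \|af\|_\cF\le\frac2\Theta\|a\|_\cC\|f\|_\cF\ \text{ if }a=a(\tau).
\end{equation}
For an expression containing an odd number of derivatives $\p_X$, we exchange the two values of $\lambda$. Then \eqref{alg} still holds, and $\p_X$ acts on the norms as multiplication by its symbol.

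\section{Linear instability}\label{sec-lin}

In this section $\nabla=(\p_X,\p_z)$ and $\Delta=\p_X^2+\p_z^2$, with $\p_\theta$ replaced by $\p_\theta^\flat$.

\subsection{The neutral wave}

Choose $t_1\in C_c^\infty(-2,2)$ with $t_1(s)=s$ on $[-1,1]$ and $|t_1|\le2$. The rescaled boundary layer is
$$
V(\tau,z)=\alpha^{-1}U_\bl\big(T^\nu+\nu^{1/4}T\,t_1(\tau/T),\,\alpha z\big).
$$
It solves $V_\tau=\eta^2V_{zz}$ for $|\tau|\le T$. Let $V_*(z)$ equal $z$ on $[0,2]$ and $U(\alpha z)/\alpha$ for $z\ge3$, the two being joined by a fixed cutoff. The times involved lie in $[T^\nu/3,2T^\nu]$, and $T^\nu\le\alpha^2$. The heat kernel, applied to the odd extension of $U$, gives for $l\le3$
\begin{equation}\label{base}
|(T\p_\tau)^j\p_z^l(V-V_*)|+|V_*''|+|V_*'''|\le C_j\,\alpha\, e^{-\beta_0\alpha z}.
\end{equation}
(For $l=3$ we use $U''(0)=0$ in regime A, and $T^\nu=\alpha^2$ in regime B.) In regime B, all derivatives of $V-z$ are $O(\alpha)$ on $[0,3]$. In regime A, the hypothesis on $U''$ gives
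\begin{equation}\label{flat}
V_{zz},\ V_{zzz}=O(\nu^j)\quad\text{on }[0,3],\ \text{for every }j .
\end{equation}

For $c_*$ close to $1$, let $W_*=V_*-c_*$. Then $W_*\asymp w$ for $z\ge3/2$, and $\int|V_*'|/w\le CL$. Fix a smooth cutoff $\chi$ which vanishes on $[3/4,5/4]$ and equals $1$ outside $(1/2,3/2)$. To a function $\phi$ vanishing at $z=0$, with $\theta$-mean $\langle\phi\rangle$ and $\tilde\phi=\phi-\langle\phi\rangle$, we associate
\begin{equation}\label{split}
\psi=\langle\phi\rangle+(1-\chi)\tilde\phi,\qquad\zeta=-\chi\tilde\phi/W_*,\qquad\text{so that }\ \phi=\psi-W_*\zeta .
\end{equation}
Its norm is
$$
|\phi|_\cS=\sup_z\varpi\big(w|\nabla\psi|+w^2|\nabla\zeta|\big)+\int_0^\infty\varpi\big(w|\nabla^2\psi|+w^2|\nabla^2\zeta|\big)dz .
$$
Note that $\sup|\zeta|\le C|\phi|_\cS$. To see this, integrate $\zeta_z$ for $z\le1/\alpha$, and use $kw^2\ge1$ beyond. Rayleigh's operator is
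$$
R\phi=\Delta\psi-W_*\Delta\zeta-2V_*'\zeta_z=\Delta\phi-V_*''\tilde\phi/W_* .
$$
It is not singular, because $V_*''=0$ near $z=c_*$. The next lemma is proved in the appendix.

\begin{lemma}\label{lem-Ray}
There are $c_*=1+O(\alpha^{1/2})$ and $\phi_*(z)$, equal to $\alpha^{-2}\sinh\alpha^2z$ on $[0,2]$, such that $R(\phi_*\cos\theta)=0$, $|\phi_*|\le C\bar zw$ and $|\phi_*|_\cS\le CL(1+\lambda)$. Let $\zeta_*=-\chi\phi_*/W_*$ and $e=\zeta_*''-\alpha^4\zeta_*$. Then
$$
I_*:=\int_0^\infty\phi_*e\,dz=1+O(\alpha^{1/2}).
$$
For $f\in\cF$, the problem
$$
R\phi+(c'\cos\theta-\eta^2g'\sin\theta)\,e=f,\qquad \phi|_{z=0}=0,\qquad\hat\phi_1^\pm|_{z=2}=0
$$
has a unique solution $(\phi,c'(\tau),g'(\tau))$, and $\|\phi\|_\cS+\|c'\|_\cC+\|g'\|_\cA\le CL^2\|f\|_\cF$. At each frequency,
\begin{equation}\label{slope}
\Big|\phi_z(0)+\int_0^2f\,dz\Big|\le CL^2(1+k)\int_0^\infty\bar zw|f|\,dz .
\end{equation}
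\end{lemma}

Here and below, $c'$ and $g'$ denote corrections, not derivatives.

\subsection{Linear estimates}

Set $g_*=(2c_*)^{-1/2}I_*^{-1}=2^{-1/2}+o(1)$. The vorticity near the wall and the vorticity above the critical layer will be governed by
\begin{align*}
\cH_w&=\eta^{-2}(g_*+D)-\eta^{-4}c_*\p_\theta^\flat-\p_z^2&&\text{on }z>0,\\
\cH_u&=\eta^{-2}(g_*+D)+\eta^{-4}W_*(\max(z,2))\,\p_\theta^\flat-\p_z^2&&\text{on }z\in\RR .
\end{align*}
On $e^{i\sigma\tau\pm in\theta}$, each has the form $\mu^2-\p_z^2$ with $\Re\mu^2=g_*\eta^{-2}$. Hence $\Re\mu\ge\max(0.8/\eta,|\mu|/\sqrt2)$. Since $\eta^2|\sigma^\flat|\le\eta^{1/5}$, we have $|\mu|\asymp M$ for $\cH_w$. For $\cH_u$ we have $|\mu|\asymp M_u$, where $M_u$ is $M$ with $n^\flat$ replaced by $n^\flat w$. Let $\ell=\eta^5$, so that $\ell M\le1$, and define
\begin{align*}
|f|_{\cW'}&=\int_0^\infty(z+\ell)^2e^{z/2\eta}|f|\,dz,&|q|_\cW&=\big|\,|q_{zz}|+M|q_z|+M^2|q|\,\big|_{\cW'},\\
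|f|_{\cU'}&=\int_\RR we^{\alpha^5z+(3-z)_+/2\eta}|f|\,dz,&|q|_\cU&=\big|\,|q_{zz}|+M_u|q_z|+M_u^2|q|\,\big|_{\cU'} .
\end{align*}
The formula $q(z)=\int_z^\infty(z'-z)q_{zz}(z')dz'$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{wallemb}
\sup_ze^{z/2\eta}\big[(z+\ell)|q|+(z+\ell)^2|q_z|\big]+\int_0^\infty e^{z/2\eta}(1+Mz)|q|\,dz\le C|q|_\cW .
\end{equation}
In particular $|q|_\cF\le C|q|_\cW$, because $\lambda\le M$. Similarly, $|q|_\cU$ controls the suprema of $q$ and $q_z$ with the weight of $\cU'$, and $|q|_\cF\le C\eta|q|_\cU$.

\begin{lemma}\label{lem-heat}
The operator $\cH_u:\cU\to\cU'$ has an inverse bounded by $C$. The solutions of $\cH_wq=f$ in $\cW$ are $q=q_1+B\mu e^{-\mu z}$, where $B$ is a constant, $\int q_1=0$ and $|q_1|_\cW\le C|f|_{\cW'}$. Also $|\mu e^{-\mu z}|_\cW\le C$.
\end{lemma}

\begin{proof}
For $\cH_u$, use the kernel $(2\mu(z'))^{-1}e^{-\mu(z')|z-z'|}$. The logarithm of the weight has slope at most $C+1/2\eta$, which is smaller than $\frac23\Re\mu$. Hence this kernel maps $\cU'$ to $\cU$. Since $|\mu(z)^2-\mu(z')^2|\le C|\mu(z')|^2|z-z'|$, it is a right inverse up to an error of norm $O(\eta)$, which a Neumann series removes. Uniqueness follows from $\Re\mu^2>0$.

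For $\cH_w$, we define $q_1$ by the kernel
$$
G(z,z')=\frac1{2\mu}\big(e^{-\mu|z-z'|}+e^{-\mu(z+z')}-2e^{-\mu z}\big),\qquad\int_0^\infty G\,dz=0 .
$$
We need $|M^2G|_{\cW'}+|M\p_zG|_{\cW'}\le C(z'+\ell)^2e^{z'/2\eta}$. For $Mz'\ge1$ this holds term by term. Let $Mz'\le1$. For $z<z'$ we have $|G|\le Cz'$ and $|\p_zG|\le C$. For $z>z'$ we have $G=\mu^{-1}e^{-\mu z}(\cosh\mu z'-1)$, where $|\cosh\mu z'-1|\le CM^2z'^2$. The bound follows, using $\ell M\le1$. The equation then controls $\p_z^2q_1$.
\end{proof}

We collect the unknowns in $\Xi=(\phi_1,q_w,q_u,c',g')$, with the norm
$$
\|\Xi\|=\|\phi_1\|_\cS+\|q_w\|_\cW+\|q_u\|_\cU+\|c'\|_\cC+\|g'\|_\cA .
$$
We always require that $\phi_1$ vanish at $z=0$, and that its first harmonic vanish at $z=2$.

\begin{prop}\label{prop-lin}
The system
\begin{equation}\label{principal}
\begin{gathered}
R\phi_1+(c'\cos\theta-\eta^2g'\sin\theta)e-q_w=f,\qquad\p_z\phi_1|_{z=0}=b,\\
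\cH_wq_w=f_w,\qquad\cH_uq_u=f_u
\end{gathered}
\end{equation}
has a unique solution, and $\|\Xi\|\le CL^4\big(\|f\|_\cF+\|b\|_\cA+\|f_w\|_{\cW'}+\|f_u\|_{\cU'}\big)$.

Let $\Xi_*$ be the solution for $f=\eta^2g_*e\sin\theta$, $b=-\cos\theta$ and $f_w=f_u=0$. It is independent of $\tau$, $\|\Xi_*\|\le CL^5$, and its component $g'$ is $o(1)$. Its wall vorticity is
\begin{equation}\label{stokes}
q_*=\Re\big(B\mu e^{-\mu z+i\theta}\big),\qquad B=1+o(1),\qquad\eta^2\mu=\sqrt{c_*}\,e^{-i\pi/4}+o(1).
\end{equation}
\end{prop}

\begin{proof}
Write $q_w=q_1+B\mu e^{-\mu z}$, and apply Lemma \ref{lem-Ray} to $f+q_w$. By \eqref{slope}, the coefficient of $B$ in $\p_z\phi_1(0)$ is $-1+O(L^2(1+k)/M)=-1+o(1)$. So the boundary condition determines $B$. The estimate and \eqref{stokes} follow. For $\Xi_*$, multiply the first equation by $\phi_*=z+O(z^2)$ and integrate:
$$
\big(c'\cos\theta-\eta^2(g_*+g')\sin\theta\big)I_*=\int_0^\infty\phi_*q_*\,dz=\frac{\eta^2}{\sqrt{2c_*}}\big(\cos\theta-\sin\theta+o(1)\big).
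$$
By the choice of $g_*$, this gives $g'=o(1)$.
\end{proof}

The last identity is the Tollmien--Schlichting instability: the phase shift in the Stokes layer \eqref{stokes} produces the positive growth rate $g_*$.

\section{Approximate solutions}\label{sec-app}

Let $\VV$ be the space of divergence free fields in $H^1_0(\Omega)$.

\begin{theorem}\label{th-app}
In regimes A and B, for every $N'$ and all small $\nu$, there is a field $u_\app$ on $[0,T^\nu]$ with $u_\app(0)=U_\bl(0)$, $u_\app-U_\bl\in L^2(0,T^\nu;\VV)$, $\|u_\app\|_{L^\infty}\le\nu^{-C}$, and
$$
\big\|\p_tu_\app+(u_\app\cdot\nabla)u_\app-\nu\Delta u_\app\big\|_{L^2(0,T^\nu;\VV')}\le\nu^{N'}.
$$
At time $T^\nu$, we have $|u_\app-U_\bl|\ge\alpha r_0/3$ on a set $\Sigma$ of measure $|\Sigma|\asymp\alpha\sqrt\nu$. Moreover, there is $\varphi\in C_c^\infty(\Omega)$ with $\|\varphi\|_{L^1}=1$ and $\|\nabla\varphi\|_{L^2}\le\nu^{-C}$ such that, at time $T^\nu$,
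$$
\int_\Omega(\omega_\app-\omega_\bl)\,\varphi\ \ge\ r_0\,\eta^{-2}\nu^{-1/2}/C .
$$
\end{theorem}

\subsection{Formal construction}

Let $\vartheta$ be a smooth cutoff, equal to $1$ for $\tau\le1$ and to $0$ for $\tau\ge2$. Given $\Xi$, we set
$$
c=c_*+c',\quad g=g_*+g',\quad\phi=\phi_*\cos\theta+\phi_1,\quad r(\tau)=r_0\,\vartheta(\tau)\exp\int_0^\tau g,\quad W=V-c .
$$
We define $\psi,\zeta$ from $\phi$ by \eqref{split}, and likewise $\zeta_1$ from $\phi_1$. The coordinate $z$ and the stream function are given by
\begin{equation}\label{ansatz}
Y=z+r\zeta,\qquad\Psi=\int_0^zW+r\pi,\qquad\pi=\psi-\cD\zeta,\qquad\cD=\eta^2(g+D)\p_\theta^{-1}.
\end{equation}
Put $J=1+r\zeta_z$, $u=\Psi_z/J$ and $a_\zeta=J^{-2}(r\zeta_X^2-2\zeta_z-r\zeta_z^2)$. In the variables $(\tau,\theta,z)$, the Laplacian of \eqref{scaled} becomes
$$
\Delta_\zeta=\cL-\frac rJ(\cL\zeta)\p_z,\qquad\cL=\p_X^2-\frac{2r\zeta_X}J\p_X\p_z+(1+ra_\zeta)\p_z^2 .
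$$
For $\tau\le1$ we have $\Psi_\theta+\eta^2\p_\tau(r\zeta)=r\psi_\theta+\eta^2r(\p_\tau-D)\zeta$. Up to the truncation error \eqref{filter}, it follows that
\begin{equation}\label{Tz}
\cT=\eta^2\p_\tau+u\,\p_\theta-rJ^{-1}\psi_\theta\,\p_z-\eta^4\Delta_\zeta .
\end{equation}
Since $\psi_\theta=0$ outside $1/2<z<3/2$, the lines $z=\mathrm{const}$ move with the fluid there.

We look for a vorticity of the form $V_z+r(q_w+q_u+F)$. The function $F$ is given for the moment, and will account for the critical layer. The relation between $\Psi$ and its vorticity, and the no-slip condition, read
\begin{gather}
\Delta_\zeta\pi-\frac WJ\cL\zeta+a_\zeta V_z=q_w+q_u+F,\label{E}\\
\pi_z+c\,\zeta_z=0\quad\text{at }z=0 .\label{BC}
\end{gather}
For $-T\le\tau\le1$, \eqref{Tz} gives
\begin{equation}\label{source}
\cT V_z=-r\big(J^{-1}\psi_\theta V_{zz}+\eta^4S\big),\qquad S=a_\zeta V_{zzz}-J^{-1}(\cL\zeta)V_{zz}.
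\end{equation}
Where $\psi_\theta=0$, it also gives $\cT(rq)=\eta^4r\cM q$ up to truncation, with
$$
\cM=\eta^{-2}(g+D)+\eta^{-4}u\,\p_\theta^\flat-\Delta_\zeta .
$$
We impose
\begin{equation}\label{para}
\cH_wq_w=1_{z<\sqrt\eta}\,(\cH_w-\cM)q_w,\qquad\cH_uq_u=1_{z>2}\,(\cH_u-\cM)q_u+1_{z>3}\,S .
\end{equation}
Thus $\cM q_w=0$ for $z<\sqrt\eta$, and $\cM q_u=1_{z>3}S$ for $z>2$. Outside these regions, $q_w$ and $q_u$ are exponentially small. In \eqref{E}, in $S$ and in \eqref{para}, we use the truncated derivative $\p_X=\alpha^2\p_\theta^\flat$.

\subsection{Estimates}

\begin{lemma}\label{lem-r}
On the ball $\|g'\|_\cA\le1/4$, the map $g'\mapsto r\in\cC$ is bounded and Lipschitz, with constants $C\Theta r_0$.
\end{lemma}

\begin{proof}
First take $m=0$ in \eqref{norm}, and write
$$
r=r_0\sum_{j\ge0}\frac{\vartheta(\tau)\tau^je^{g_*\tau}}{j!}\Big(\int_0^1g'(t\tau)\,dt\Big)^j .
$$
Dilations preserve the $\cA$ norm. The functions $\vartheta e^{a\tau}$ are bounded in $\cA$ for $|a-g_*|=1/2$. By Cauchy's formula, the fraction has norm at most $C2^j$. This proves both bounds in $\cA$, with constants $Cr_0$. The argument also applies with derivatives of $\vartheta$ in place of $\vartheta$, hence to $\p_\tau r=gr+r_0\vartheta_\tau\exp\int_0^\tau g$. This pays for the weight $\lambda$.

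For $1\le j\le m$, use this equation to compute $(\rho\p_\tau)^jr$ and $\p_\tau(\rho\p_\tau)^jr$. Each term contains at most $j$ derivatives $\rho\p_\tau$ of $g$, and at least one factor $\rho$ or a derivative of $\rho$. The latter have norm $O(T\eta^{1/100})$. These terms are therefore smaller than $r_0$ for small $\nu$.
\end{proof}

\begin{prop}\label{prop-wave}
Fix $m$ and one of the scales (S1), (S2). If $\|F\|_\cF\le L^{-10}$, the system \eqref{E}, \eqref{BC}, \eqref{para} has a unique real solution $\Xi[F]$ with $\|\Xi[F]-\Xi_*\|\le L^{-5}$. It satisfies
$$
\|\Xi[F_1]-\Xi[F_2]\|\le CL^4\|F_1-F_2\|_\cF,\qquad\|\Xi[0]-\Xi_\lin\|\le L^C(r_0+\alpha),
$$
where $\Xi_\lin$ is independent of $\tau$.
\end{prop}

By uniqueness for $m=0$, the solution does not depend on $m$ or on the scale.

\begin{proof}
At $r=0$, the left side of \eqref{E} is $\Delta\pi-W\Delta\zeta-2V_z\zeta_z$. Let $N_r$ be the left side of \eqref{E} minus this expression. Our system is \eqref{principal} with
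\begin{align*}
f&=\eta^2g_*e\sin\theta+F+q_u+(\cD-c')\Delta\zeta_1+(V-V_*)\Delta\zeta+2(V-V_*)_z\zeta_z-N_r,\\
b&=-\cos\theta+(\cD-c')\zeta_z|_{z=0},
\end{align*}
and with $f_w,f_u$ given by the right sides of \eqref{para}. Let $\cN(\Xi)$ denote these data, without the two terms which define $\Xi_*$. On our ball we have $\|\Xi\|\le CL^5$ and $\|g'\|_\cA\le2L^{-5}$. We estimate $\cN$ term by term.

\emph{Terms containing $\cD$ or $c'$.} The operator $\cD$ has norm at most $C/\Theta$ on $\cA$, $\cC$ and $\cF$, although it exchanges sines and cosines. Indeed, let $\lambda$ and $\lambda'$ be the weights of its input and output. Then
$$
\eta^2(1+\lambda'\bar z)\le\eta^2+\bar z\le\Theta^{-1}(1+\lambda\bar z),
$$
which handles $\eta^2g$. For $\eta^2D$ acting on a cosine, we have $|\sigma^\flat|(\eta^2+\bar z)\le\Theta^{-1}(1+\lambda\bar z)$. For $\eta^2D$ acting on a sine, we have $\lambda'\le\lambda$ and $\eta^2|\sigma^\flat|\le\eta^{1/5}$. Multiplication by $c'$ has norm at most $C\|c'\|_\cC/\Theta$, by \eqref{alg}. These terms of $f$ and $b$ therefore have size at most $CL^{10}/\Theta$, and Lipschitz constant at most $CL^5/\Theta$.

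\emph{The other terms of $f$.} We have $\|q_u\|_\cF\le C\eta\|q_u\|_\cU$. The terms containing $V-V_*$ are $O(\alpha L^C)$, by \eqref{base}. Expand $J^{-1}$ in a geometric series. Then $N_r$ is a convergent sum of products of three kinds of factors:
\begin{itemize}
\item at least one factor $r$;
\item elements of $\cC$, taken among $\nabla\zeta$, $\nabla\pi$ and $W/w$;
\item one element of $\cF$, taken among $\nabla^2\pi$, $w\nabla^2\zeta$ and $V_z\nabla\zeta$.
\end{itemize}
Each product contains an even number of derivatives $\p_X$. By \eqref{alg} and Lemma \ref{lem-r}, the size and the Lipschitz constant of $N_r$ are $O(r_0L^C)$.

\emph{The terms $f_w$ and $f_u$.} We have
$$
\cM-\cH_w=\eta^{-2}g'+\eta^{-4}(u+c_*)\p_\theta^\flat-(\Delta_\zeta-\p_z^2).
$$
On $z<\sqrt\eta$, the coefficient $u+c_*$ equals $-c'+o(1)$. In the last term, $k^2\le\eta M^2$, and the coefficients of $\p_X\p_z$ and $\p_z^2$ are $o(1)$. The coefficient of $\p_z$ is $o(1)$ in $L^1_z$, and it is paired with the bound on $q_z$ in \eqref{wallemb}. Finally,
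$$
\|\eta^{-2}g'q_w\|_{\cW'}\le C\|g'\|_\cA\big(\eta^2\|q_*\|_\cW+\|q_w-q_*\|_\cW\big),
$$
because $M\ge\eta^{-2}$ on the harmonic of $q_*$. The operator $\cM-\cH_u$ is treated in the same way. There $(u-W_*)/w=-c'/w+o(1)$ on $z>2$, and $\|q_u\|_\cU\le L^{-5}$. By \eqref{base}, the size and the Lipschitz constant of $1_{z>3}S$ in $\cU'$ are $O(\alpha L^C)$.

Altogether, $\cN$ has Lipschitz constant at most $CL^{-5}$ on the ball, and $\|\cN(\Xi_*)\|\le CL^{-10}$. By Proposition \ref{prop-lin}, we obtain a contraction of the ball. The dependence on $F$ follows. Let $\Xi_\lin$ be the fixed point obtained on replacing $(r,V,F)$ by $(0,V_*,0)$. That map preserves functions independent of $\tau$, and it differs from the map for $F=0$ by $O(L^C(r_0+\alpha))$.
\end{proof}

We also need some bounds which are pointwise in $z$.

\begin{lemma}\label{lem-point}
Let $q=q_w+q_u+F$. For almost every $z$,
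\begin{equation}\label{point}
\|\psi_{zz}(z)\|_\cA+w\|\zeta_{zz}(z)\|_\cA\le C\|q(z)\|_\cA+L^C(1+\alpha^2n_1)e^{-\alpha^5z}.
\end{equation}
In regime B, the following also hold.
\begin{itemize}
\item[(i)] On the unit ball of $L^2_z(\cA)$, the map $F\mapsto\nabla^2\phi\in L^2([1/4,7/4];\cA)$ is Lipschitz with constant $L^C$, the data being measured in both $\cF$ and $L^2_z(\cA)$.
\item[(ii)] If the derivatives $\p_z^lF$ are bounded in $\cA$ on $[1/3,5/3]$, then so are the $\p_z^l\phi$ and the $\p_z^l\zeta$. They depend on $F$ in a Lipschitz way, with constants $C_lL^{C_l}$.
\end{itemize}
\end{lemma}

\begin{proof}
In \eqref{E}, the terms with two derivatives in $z$ are $(1+ra_\zeta)(\psi_{zz}-\cD\zeta_{zz}-u\zeta_{zz})$. Let $\Phi=\psi_{zz}-W_*\zeta_{zz}$. By \eqref{split}, $\psi_{zz}$ and $w\zeta_{zz}$ are bounded linear functions of $\Phi$, up to terms in $\tilde\phi$ and $\tilde\phi_z$ supported in $[1/2,3/2]$. The operator $\cD$ and the coefficients $ra_\zeta$ and $(u-W_*)/w$ are small. At fixed $z$, \eqref{E} therefore reads
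$$
(1+\mathcal K)\Phi=q+\text{lower order terms},\qquad\|\mathcal K\|_{\cA\to\cA}\le1/2 .
$$
The lower order terms are controlled by the supremum in $\|\phi\|_\cS$, since $\p_X$ has norm at most $\alpha^2n_1$. This gives \eqref{point}. Subtracting two such identities gives (i).

In regime B, $\p_X$ is bounded by $\alpha$. On $[1/3,5/3]$, the functions $q_w$ and $q_u$ solve homogeneous equations with constant coefficients, so all their derivatives are exponentially small. We thus have an ordinary differential equation for $\phi$ in the algebra $\cA$, which is smooth in $z$ and analytic in the unknowns. Differentiating it gives (ii).
\end{proof}

In regime A we take $F=0$. By \eqref{flat}, the part $z<3$ of the source \eqref{source} can be neglected, and we may go directly to Section \ref{sec-rem}.

\subsection{The critical layer}

In regime B we must absorb the part $z<3$ of \eqref{source}. It has size $\alpha=\eta^P$, so that losses of fixed powers of $\eta$ are harmless. The difficulty is to show that the response varies slowly enough in time to fit the scale (S2).

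In this section, coefficients without a superscript are those of $\Xi[0]$. We put $\p_Y=J^{-1}\p_z$ and
$$
\cV=\eta^2\p_\tau+u\p_\theta-r\psi_\theta\p_Y,\qquad\cP=\cV+\eta^2g-\eta^4\p_Y^2 .
$$
On the set $-T\le\tau\le1$, $1/3\le z\le5/3$, we write $a=\cO(\delta)$ if the derivatives of $a$ of each order $j$ are bounded by $C_j\delta\eta^{-(1+j)/50}$. Such bounds come from Proposition \ref{prop-wave} in the scale (S1), and from Lemma \ref{lem-point}. Note that $\alpha$ and $\eta^2$ are smaller than $r_0^2$.

Let $\gamma$ be the constant value of $g$ for $\Xi_\lin$. Then $r=r_0e^{\gamma\tau}+\cO(r_0^2)$ and $u_z=1+\cO(r_0)$. We may use $p=u$ as the vertical coordinate on this set, which gives
$$
\cV=\eta^2\p_\tau+p\,\p_\theta+G\,\p_p,\qquad G=\cV u .
$$
Since $u=W+r(\psi_z-W\zeta_z)+\cO(r_0^2)$, we find
$$
G=r\,\p_\theta\big[W(\psi_z-W\zeta_z)-\psi\big]+\cO(r_0^2).
$$
The $z$-derivative of the bracket is $W(\psi_{zz}-W\zeta_{zz}-2\zeta_z)+\cO(\alpha)$, and this is $\cO(r_0)$ by \eqref{E}. Evaluating the bracket at $z=1$ and comparing with $\Xi_\lin$, we get
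\begin{equation}\label{pend}
G=r_0e^{\gamma\tau}G_1(\theta)+\cO(r_0^2),\qquad G_1=\cO(1).
\end{equation}
So the flow is that of a pendulum whose width grows like $e^{\gamma\tau/2}$. We shall differentiate along this dilation. For $-T\le\tau\le1$, let
$$
\rho=\eta^{13/10}\big(1+r_0^{-1}e^{\gamma\tau}\big)^{-1/2},\qquad\beta=-\frac{2\rho_\tau}\rho=\frac{\gamma e^{\gamma\tau}}{r_0+e^{\gamma\tau}}\ge0 ,
$$
and extend $\rho$ so that (S2) holds. Let $\chi_1$ be a cutoff, equal to $1$ on $[1/2,3/2]$ and supported in $(1/3,5/3)$. Define
$$
\Gamma_1=\rho(\p_\tau+b_1\p_z),\quad\Gamma_2=K^{-1}(\p_\theta+b_2\p_z),\qquad b_1=\chi_1\frac{\beta u/2-u_\tau}{u_z},\quad b_2=-\chi_1\frac{u_\theta}{u_z}.
$$
We write $\Gamma^\ba$ for a product of $|\ba|$ of these fields.

We work with functions on $\{\tau<1,\ z>0\}$ which vanish for $\tau\le-T$. Let $H$ be the space $L^2(e^{2(z-2)_+}d\tau\,d\theta\,dz)$. Let $E$ consist of the functions vanishing at $z=0$, with norm $\|Q\|_H+\eta\|Q_z\|_H$. Let $E'$ be its dual for the scalar product of $H$.

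\begin{lemma}\label{lem-pass}
The solution of $\cP Q=f$, $Q|_{z=0}=0$ satisfies, for each $j$ and small $\nu$,
$$
\sum_{|\ba|\le j}\|\Gamma^\ba Q\|_E\le C_j\eta^{-2}\sum_{|\ba|\le j}\|\Gamma^\ba f\|_{E'} .
$$
\end{lemma}

\begin{proof}
Call a coefficient $a$ \emph{admissible} if all the $\Gamma^\ba a$ and $\bar z\p_z\Gamma^\ba a$ are bounded. By Hardy's inequality, it is then a bounded multiplier on $E$ and $E'$. By \eqref{point} and \eqref{wallemb}, $J^{\pm1}$ is admissible. So are $(1-\chi_1)u_\tau/u$ and $(1-\chi_1)u_\theta/u$, which moreover are $o(1)$.

Multiply the equation by $Je^{2(z-2)_+}Q$ and integrate. The weight is constant where $\psi_\theta\ne0$. The divergence of $J\cV$ is $\eta^2r(\p_\tau-D)\zeta_z=o(1)\eta^2$, and $g\ge1/2$. This gives the case $j=0$. The same estimate holds for $\cP+\eta^2d$ whenever $d\ge-1/4$.

Let $\cR$ denote any sum of operators $a(\eta\p_Y)^ia'(\eta\p_Y)^{i'}$, with $i,i'\le1$ and $a,a'$ admissible. Such operators map $E$ to $E'$. Their class is stable under commutation with $\Gamma_i$, because $[\Gamma_i,\p_Y]=a\p_Y$ with $a$ admissible. We claim that
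\begin{equation}\label{comm}
[\Gamma_i,\cP]=a_i\cP+\eta^2(d_i\Gamma_1+\cR),\qquad d_1\ge-o(1),\quad d_2=o(1),
\end{equation}
with admissible $a_i$ and $d_i$. It suffices to prove this for $\cV$, since $\cP-\cV$ is of the form $\eta^2\cR$.

In the coordinates $(\tau,\theta,p)$, let $\Gamma'=\p_\tau+\frac\beta2p\p_p$. Then $\Gamma_1=\rho\big(\chi_1\Gamma'+(1-\chi_1)\p_\tau\big)$, where the last $\p_\tau$ is taken at fixed $z$. Also $\cV\chi_1=0$. A direct computation gives
$$
[\Gamma',\cV]=\frac\beta2(\cV-\eta^2\Gamma')+\big(\Gamma'G-\beta G+\cO(\eta^2)\big)\p_p .
$$
By \eqref{pend} and the identity $(\gamma-\beta)r_0e^{\gamma\tau}=\beta r_0^2$, the coefficient of $\p_p$ is $\cO(r_0^2)$. After multiplication by $\rho$, this term is of the form $\eta^2\cR$, because $\rho r_0^2\le\eta^{3+1/10}$. On the support of $1-\chi_1$ we have $\cV=\eta^2\p_\tau+u\p_\theta$ and $|u|\ge w/C$. There,
$$
[\p_\tau,\cV]=\frac{u_\tau}u(\cV-\eta^2\p_\tau),\qquad[\p_\theta,\cV]=\frac{u_\theta}u(\cV-\eta^2\p_\tau).
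$$
Finally, the derivative of $\rho$ contributes $\frac\beta2\eta^2\Gamma_1$. This proves \eqref{comm} for $i=1$, with
$$
d_1=(1-\chi_1)\Big(\frac\beta2-\frac{u_\tau}u\Big).
$$
For $i=2$, the commutator of $\cV$ with $K^{-1}\p_\theta$, taken at fixed $p$, is $\eta^4G_\theta\p_p$. Thus \eqref{comm} holds with $d_2=-(1-\chi_1)u_\theta/(K\rho u)$.

Now use \eqref{comm} in the form $\cP\Gamma_i=(\Gamma_i-a_i)\cP-\eta^2(d_i\Gamma_1+\cR)$. Let $\Gamma^\ba$ have length $j$ and contain $l$ factors $\Gamma_1$. Then $(\cP+l\eta^2d_1)\Gamma^\ba Q$ is a sum of three kinds of terms:
\begin{itemize}
\item admissible multiples of $\Gamma^{\ba'}f$, with $|\ba'|\le j$;
\item terms $\eta^2\cR\Gamma^{\ba'}Q$, with $|\ba'|<j$;
\item terms $\eta^2d_2\Gamma^{\ba'}Q$, with $|\ba'|=j$.
\end{itemize}
We apply the basic estimate, sum over $\ba$, absorb the terms of the last kind, and conclude by induction. Existence, and the justification of these computations, follow as usual by regularizing this linear equation.
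\end{proof}

The solution $Q$ is regular along $\Gamma_1$, whereas Proposition \ref{prop-wave} needs regularity along $\rho\p_\tau$. We therefore pass only two moments of the critical layer to that proposition. Let $\chi_2$ equal $1$ on $[1/3,5/3]$ and be supported in $(1/4,7/4)$. Choose $e_0,e_1\in C_c^\infty(3/4,5/4)$ with $\int z^ie_j\,dz=\delta_{ij}$, and recall that $Y=z$ on their support. To a function $\tilde Q$ we associate
$$
I_i=\int Y^i\chi_2\tilde Q\,dY,\qquad\p_Y^2\psi^c=\chi_2\tilde Q-I_0e_0-I_1e_1,\qquad F=\vartheta(\tau+1)\big(\tilde Q-\p_Y^2\psi^c\big).
$$
The two moments of $\p_Y^2\psi^c$ vanish, so we can take $\psi^c$ supported in $1/4\le z\le7/4$.

We mark the coefficients of $\Xi[F]$ with a superscript $F$, and we add $r^F\psi^c$ to its stream function \eqref{ansatz}. By \eqref{Tz}, the operator $Q\mapsto(J^F/r^F)\,\cT(r^FQ)$ of the resulting flow is, up to truncation,
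$$
\cP_FQ=\eta^2J^F(\p_\tau+g^F)Q+(\Psi^F+r^F\psi^c)_zQ_\theta-r^F(\psi^F+\psi^c)_\theta Q_z-\eta^4\nabla\cdot(A^F\nabla Q).
$$
Here $A_{11}=J$, $A_{12}=A_{21}=-r\zeta_X$ and $A_{22}=(1+r^2\zeta_X^2)/J$. In $\cP_F$, and in $\Delta_\zeta^F$ below, the derivatives are not truncated. We wish to solve
\begin{equation}\label{crit}
\cP_FQ=S_F,\qquad Q=\tilde Q+(\Delta^F_\zeta-\p_Y^2)\psi^c,
\end{equation}
where
$$
S_F=\big(1-\vartheta(\tau+T+1)\big)\,1_{z<3}\,\big[(\psi^F+\psi^c)_\theta V_{zz}+\eta^4J^FS^F\big].
$$
For $\tau\le0$, the second equation says that $Q=F+\Delta_\zeta^F\psi^c$. Let
$$
N_j(Q,\tilde Q)=\sum_{|\ba|\le j}\big(\|\Gamma^\ba Q\|_E+\|\Gamma^\ba\tilde Q\|_H\big).
$$

\begin{lemma}\label{lem-iter}
There is an absolute constant $P$ with the following property. For all $j,N''$ and small $\nu$, there is a pair with $N_j(Q,\tilde Q)\le\alpha^{1/2}$ which solves \eqref{crit} up to errors $O(\eta^{N''})$. The error is measured in $E'$ for the first equation, and in $H$, together with its $\Gamma_1$ derivative, for the second. Moreover $\|F\|_\cF\le L^{-10}$, in the scale (S2) with $m=j-4$.
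\end{lemma}

\begin{proof}
Define a map $(Q,\tilde Q)\mapsto(Q^+,\tilde Q^+)$ by
$$
J\cP Q^+=(J\cP-\cP_F)Q+S_F,\qquad\tilde Q^+=Q^+-(\Delta_\zeta^F-\p_Y^2)\psi^c .
$$
In this proof, a bound is called \emph{tame} if it loses a factor $C_j\eta^{-C}$ and a fixed number of derivatives $\Gamma$. The exponent $C$ is independent of $j$ and $P$.

\emph{The map $\tilde Q\mapsto F$.} On the support of $1-\chi_2$, the fields $\Gamma_i$ are $\rho\p_\tau$ and $K^{-1}\p_\theta$. When we differentiate the moments $I_i$, the terms $b_i\p_z$ can be integrated by parts. So $F$ is regular along $\rho\p_\tau$ and $K^{-1}\p_\theta$. It is supported in $[-T,1]$, and two more derivatives in each of $\tau$ and $\theta$ make its Fourier transform integrable. Hence this linear map is tame with values in $\cF$ and in $L^2_z(\cA)$. On $[1/3,5/3]$, $F$ is a combination of $e_0$ and $e_1$, so Lemma \ref{lem-point}(ii) applies.

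\emph{The map $\tilde Q\mapsto\psi^c$.} Since $[\Gamma_i,\p_Y]=a\p_Y$, the functions $\Gamma^\ba\p_z^l\psi^c$, $l\le2$, have tame bounds in $H$. By Sobolev's inequality along $\Gamma_1$ and $\Gamma_2$, the functions $\Gamma^\ba\psi^c_z$ and $\Gamma^\ba\psi^c_\theta$ have tame bounds in $L^\infty$.

\emph{The coefficients.} We apply Proposition \ref{prop-wave} in the scale (S2), together with Lemmas \ref{lem-r} and \ref{lem-point}. The functions $g^F$, $J^F$, $\Psi_z^F$, $r^F\psi_\theta^F$ and $r^F\zeta^F$, and their $\Gamma$ derivatives, are tame Lipschitz functions of $\tilde Q$ with values in $L^\infty$. The same holds for $\nabla^2\zeta^F$, with values in $L^\infty_{\tau,\theta}L^2_z$ on $[1/4,7/4]$ and in $L^\infty_{\tau,\theta}L^1_z$ on $[0,3]$. Here the terms $b_i\p_z$ of $\Gamma_i$ are handled by Lemma \ref{lem-point}(ii). They cause no loss, because they carry a factor $\rho$ or $K^{-1}$.

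\emph{The operators.} When $\tilde Q=0$, the operators $J\cP-\cP_F$ and $\Delta_\zeta^F-\p_Y^2$ only contain terms with a derivative $\p_X=\alpha^2\p_\theta$. In general their coefficients are therefore tamely bounded by $\alpha+N_j$. We substitute
$$
\p_\tau=\rho^{-1}\Gamma_1-b_1\p_z,\qquad\p_\theta=K\Gamma_2-b_2\p_z .
$$
The first operator is in divergence form at top order, so it maps $E$ to $E'$, with a loss of two derivatives $\Gamma$. The second, applied to $\psi^c$, has values in $H$. Finally, $S_F$ carries a factor $V_{zz}$ or $V_{zzz}$, which is $O(\alpha)$, and $L^1(0,3)\subset H^{-1}$.

With Lemma \ref{lem-pass}, we obtain absolute constants $C_0$ and $d$ with the following properties. The image of $(0,0)$ has norm $N_j\le C_j\eta^{-C_0}\alpha$. On the set $\{N_j\le\alpha^{1/2}\}$, we have $\|F\|_\cF\le C_j\eta^{-C_0}\alpha^{1/2}$, and the map is Lipschitz from $N_j$ to $N_{j-d}$ with constant $C_j\eta^{-C_0}\alpha^{1/2}$.

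Take $P=2C_0+6$. The Lipschitz constant is then at most $\eta$. Iterate from $(0,0)$, starting from a very large regularity index. The iterates stay in the above set, and the $i$-th increment is at most $\eta^i\alpha^{1/2}$. A finite number of steps gives the lemma.
\end{proof}

\subsection{The remainder}\label{sec-rem}

In regime A, let $F=Q=\psi^c=0$, use the scale (S1), and let $\Gamma_1=\rho\p_\tau$. In regime B, take these functions from Lemma \ref{lem-iter}. From now on all coefficients are those of $\Xi[F]$, and $-T+1\le\tau\le0$. Set
$$
\Psi_\app=\int_0^zW+r(\pi+\psi^c),\qquad\omega^\sharp=V_z+r(q_w+q_u+Q).
$$
Since $r\zeta_z=o(1)$, the change of coordinate in \eqref{ansatz} is invertible. By \eqref{BC}, $\Psi_\app$ satisfies the boundary conditions exactly. Let $v_\app$ be the corresponding velocity minus $U_\bl$, in the original variables. By \eqref{wallemb}, \eqref{point} and the weight $e^{\alpha^5z}$, the field $v_\app/r$ is bounded by $\nu^{-C}$ in $L^\infty$ and in $\VV$.

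We call a quantity \emph{negligible} if it is $O(\nu^{N'})$, where $N'$ can be made arbitrarily large by increasing $m$, $j$ and $N''$. Let $\cT$ be the exact operator \eqref{scaled} for $\Psi_\app$.

First, let $\cE=\Delta_\zeta\Psi_\app-\omega^\sharp$. By \eqref{E}, it consists of truncation errors and of the error in the second equation of \eqref{crit}. Thus $\cE$ and $\Gamma_1\cE$ are negligible in $L^2(e^{\alpha^5z})$, by \eqref{filter}, \eqref{point} and Lemma \ref{lem-iter}.

Next, by \eqref{Tz}, \eqref{source} and \eqref{para}, $J\cT\omega^\sharp$ is the sum of the following terms.
\begin{itemize}
\item Truncation errors. They are negligible by \eqref{filter}, because $q_w$ and $q_u$ are bounded by $\nu^{-C}$ in the weighted spaces $W^{2,1}$ which define $\cW$ and $\cU$.
\item The contributions of $q_w$ on $z>\sqrt\eta$ and of $q_u$ on $z<2$. By the weights, they are $O(\nu^{-C}e^{-1/(4\sqrt\eta)})$. Note that $\psi^c$ vanishes for $z<\sqrt\eta$ and for $z>2$.
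\item In regime A, the part $z<3$ of \eqref{source}, which is negligible by \eqref{flat}. In regime B, the term $r(\cP_FQ-S_F)$.
\end{itemize}
So $J\cT\omega^\sharp$ is negligible in $L^2_{\tau,\theta}L^1_z(e^{\alpha^5z/2})+E'$.

A field of $\VV$ has the form $\nabla^\perp\varphi$, with $\varphi=\p_y\varphi=0$ at the wall. Its pairing with the residual of the momentum equation equals, up to a fixed power of $\nu$ and $\alpha$, the pairing of $\varphi$ with $J\cT(\omega^\sharp+\cE)$. The norm of the field in $\VV$ controls $\nabla\varphi$ and $\nabla^2\varphi$ in $L^2$. It therefore controls $(1+z)^{-1/2}\varphi$ in $L^2_\theta L^\infty_z$, with a loss $\nu^{-C}$. This handles $J\cT\omega^\sharp$. For the other term, we write
$$
J\cT\cE=\eta^2\p_\tau(J\cE)+\p_\theta\big(\p_z\Psi_\app\,\cE\big)-\p_z\big([\p_\theta\Psi_\app+\eta^2\p_\tau(r\zeta)]\cE\big)-\eta^4J\Delta_\zeta\cE .
$$
We express $\p_\tau$ through $\Gamma_1$ and $\p_z$, and move all spatial derivatives onto $\varphi$. Hence the residual of $U_\bl+v_\app$ is negligible in $L^2_t\VV'$.

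\subsection{Proof of Theorem \ref{th-app}}

Set $u_\app=U_\bl+(1-\vartheta(\tau+T))v_\app$. It equals $U_\bl$ for $\tau\le-T+1$, and in particular at $t=0$. The cutoff varies only where $r\le Ce^{-T/2}$, which is smaller than any power of $\nu$. So the residual remains negligible.

At $\tau=0$ we have $r=r_0$. For $3/4<Y<5/4$ we have $Y=z$, and the first component of $u_\app-U_\bl$ is
$$
\alpha r_0(\phi_z+\psi_z^c)=\alpha r_0\big(\cos\theta+O(L^5/\Theta)+o(1)\big).
$$
We take for $\Sigma$ the part of this strip where $|\cos\theta|\ge1/2$.

Finally, choose $\varphi_0\in C_c^\infty(0,\infty)$ with $\int\varphi_0(s)\,\Re(\mu_0e^{-\mu_0s})\,ds=1$, where $\mu_0=e^{-i\pi/4}$. We test the rescaled vorticity against $\varphi_0(Y/\eta^2)\cos\theta$, whose $L^1$ norm is of order $\eta^2$. Near the wall, $Y=z(1+o(1))$, and the perturbation of the vorticity is $r_0q_*$ up to an error $O(r_0L^{-5})$ in $L^1$. By \eqref{stokes}, the integral is at least $r_0/C$. Normalizing, and returning to the original variables, gives the last claim. \qed

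\section{Nonlinear instability}\label{sec-non}

It remains to replace the weak residual by a force which is small in $H^s$. We use the feedback, or nudging, argument of Azouani, Olson and Titi \cite{AOT}.

Let $\mathbb A$ be the Stokes operator on $\Omega$. Let $\cE_\app$ be the residual in Theorem \ref{th-app}, and set
$$
B=\|u_\app\|_{L^\infty},\qquad\Lambda=1+4B^2\nu^{-2},\qquad\Pi=1_{[0,\Lambda]}(\mathbb A).
$$
Let $u^\nu$ solve \eqref{NS} with $u^\nu(0)=U_\bl(0)$ and
$$
f^\nu=-\nu\Lambda\,\Pi v,\qquad v=u^\nu-u_\app .
$$
This is the two dimensional Navier--Stokes system with an additional bounded linear term, so it has a unique global solution with $v\in C_tL^2\cap L^2_t\VV$. By uniqueness, $u^\nu$ is also the solution of \eqref{NS} with the resulting force regarded as given. The energy identity yields
$$
\frac12\frac d{dt}\|v\|_{L^2}^2+\nu\|\nabla v\|_{L^2}^2+\nu\Lambda\|\Pi v\|_{L^2}^2\le B\|v\|_{L^2}\|\nabla v\|_{L^2}+\|\cE_\app\|_{\VV'}\|v\|_{H^1}.
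$$
Since $\Lambda\|v\|_{L^2}^2\le\|\nabla v\|_{L^2}^2+\Lambda\|\Pi v\|_{L^2}^2$, the dissipative terms are at least $\frac\nu2(\|\nabla v\|_{L^2}^2+\Lambda\|v\|_{L^2}^2)$. By the choice of $\Lambda$, they absorb the right side up to $\nu^{-1}\|\cE_\app\|_{\VV'}^2$. Hence
$$
\sup_{t\le T^\nu}\|v(t)\|_{L^2}\le2\nu^{N'-1/2}.
$$
By elliptic regularity for $\mathbb A$, we have $\|f^\nu\|_{H^s}\le C_s\Lambda^{1+s/2}\|v\|_{L^2}$. As $\Lambda\le\nu^{-C}$, the bound \eqref{force} holds when $N'$ is large.

For large $N'$, the difference $v$ affects neither the integral over $\Sigma$ nor the integral against $\varphi$ in Theorem \ref{th-app}. By H\"older's inequality, at time $T^\nu$ and for $1\le p\le\infty$,
$$
\|u^\nu-U_\bl\|_{L^p}\ge\frac{\alpha r_0}4|\Sigma|^{1/p},\qquad\|\omega^\nu-\omega_\bl\|_{L^\infty}\ge\frac{r_0}{C\eta^2\sqrt\nu}.
$$

In regime A with $\alpha\asymp\alpha_0$, the amplitude $\alpha r_0=\alpha^2$ is of order one, and $\eta^2\asymp\nu^{1/4}$. The constant $\alpha_0$ was chosen independently of $m$, hence of $s$ and $N$. This proves Theorem \ref{th1}.

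In regime B, we have $\alpha r_0=\nu^{1/8}\eta^{-1/10}$, $r_0\eta^{-2}=\eta^{-11/10}$ and $\eta\asymp\nu^{1/(8P+8)}$. This proves the first part of Theorem \ref{th2}, with $\kappa=1/(100(P+1))$. The last part follows from regime A with $\alpha\asymp\nu^{\epsilon/3}$. \qed

\appendix

\section{Elliptic estimates}

We prove Lemma \ref{lem-Ray}, one frequency at a time. For $n=0$ we have $\phi_z=-\int_z^\infty f$. The estimates then follow because $\varpi w$ is nondecreasing. From now on $n\ge1$, so that $k\ge\alpha^2$. We let $c\in[0.9,1.1]$, and we write $W=V_*-c$, $b=W(2)=2-c$ and $\varrho=e^{\alpha^5z}$.

\paragraph{The interval $z\ge2$.} With $\phi=W\xi$, the equation $R\phi=f$ becomes
$$
(W^2\xi')'-k^2W^2\xi=Wf .
$$
Let $h$ minimize $\int_2^\infty W^2(h'^2+k^2h^2)$ under the constraint $h(2)=1$, and let $d(k)$ be the minimum. Then $0<h\le1$, and $d=-b^2h'(2)$ increases with $k$. The test function $e^{-(1+k)(z-2)}$ shows that $d\le C(1+k)$. For a decaying solution, Green's formula gives
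\begin{equation}\label{green}
b^2\xi'(2)=-d\,\xi(2)-\int_2^\infty Wfh\,dz .
\end{equation}
Multiply Kato's inequality $(W^2|\xi|')'\ge k^2W^2|\xi|-W|f|$ by $\varrho$, and integrate by parts twice. Since $|(W^2\varrho')'|\le C\alpha^5W^2\varrho\le\frac12k^2W^2\varrho$, we get
$$
k^2\int_2^\infty\varrho W^2|\xi|\le C\mathsf N,\qquad\mathsf N=\int_2^\infty\varrho w|f|+(1+k)|\xi(2)| .
$$
The equation then gives $\sup\varrho W^2|\xi'|\le C\mathsf N$. Using $\int|W'|/W\le CL$, it also gives $\int\varrho W^2|\xi''|\le CL\mathsf N$. The remaining parts of the norm are $k\int\varrho w^2|\xi'|$ and $k\sup\varrho w^2|\xi|$. They are bounded by interpolation on the intervals $[z,z+1/k]$, because $\varrho w^2$ is nondecreasing. So this interval contributes at most $CL(1+\lambda)\mathsf N$ to $|\phi|_\cS$.

\paragraph{The interval $0\le z\le2$.} Here $\phi=\phi(2)\sinh kz/\sinh2k+\int G(z,z')f(z')\,dz'$, where $G$ is the Dirichlet Green function of $\p_z^2-k^2$. It satisfies $|G|\le Cz'$ and
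$$
k|G|+|\p_zG|\le Ce^{-k|z-z'|},
$$
with an additional factor $(1+k)z'$ on the right when $z>z'$. Treating $z\le2z'$ and $z>2z'$ separately, we find for $i=0,1$
$$
\sup_zz^i\big(k|G|+|\p_zG|\big)+\int_0^2z^i\big(k^2|G|+k|\p_zG|\big)dz\le Cz'^{\,i}.
$$
So this interval contributes at most $C|f|_\cF+C(1+\lambda)(1+k)|\phi(2)|$ to $|\phi|_\cS$. Moreover,
\begin{equation}\label{sl}
\Big|\phi'(0)+\int_0^2f\Big|\le C(1+k)\int_0^2z|f|+C|\phi(2)| .
\end{equation}

\paragraph{Matching.} Let $\phi_k$ equal $\sinh kz/\sinh2k$ on $[0,2]$ and $Wh/b$ beyond, so that $0\le\phi_k\le C\bar zw$. By \eqref{green}, $\phi'$ is continuous at $z=2$ if and only if
\begin{equation}\label{match}
E(k)\,\phi(2)=-\int_0^\infty f\phi_k\,dz,\qquad E(k)=k\coth2k-\frac1b+\frac{d(k)}{b^2}.
\end{equation}
The function $E$ is increasing, and $E(k)\ge k-2$.

Let $n\in\{1,2\}$ and $z_*=\alpha^{-3/2}$. For $z\ge z_*$ we have $W=\alpha^{-1}(1+O(\alpha))$. The least energy on $[z_*,\infty)$ with $h(z_*)=a$ is therefore $na^2(1+O(\alpha))$. On $[2,z_*]$ we have $\int W^{-2}=1/b+O(\alpha^{1/2})$ and $k^2\int W^2=O(\alpha^{1/2})$. Hence
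$$
d=\min_a\big[b(1-a)^2+na^2\big]+O(\alpha^{1/2})=\frac{nb}{n+b}+O(\alpha^{1/2}),\qquad E=\frac12-\frac1{n+b}+O(\alpha^{1/2}).
$$
By continuity in $c$, there is $c_*=1+O(\alpha^{1/2})$ for which $E(\alpha^2)=0$. For this value, $E(2\alpha^2)=\frac16+O(\alpha^{1/2})$. Thus $E(k)\ge(1+k)/C$ for all $n\ge2$, and \eqref{match} gives
$$
(1+k)|\phi(2)|\le C\int_0^\infty\bar zw|f|\le C(1+\lambda)^{-1}|f|_\cF .
$$
Together with \eqref{sl}, this proves the lemma for $n\ge2$.

\paragraph{The first harmonic.} For $k=\alpha^2$, let $\phi_*=k^{-1}\sinh(2k)\,\phi_k$. It solves $R\phi_*=0$. By the above, $|\phi_*|_\cS+|e|_\cF\le CL(1+\lambda)$. Two integrations by parts give
$$
I_*=\int_0^\infty\zeta_*(\phi_*''-k^2\phi_*)\,dz=-\int_2^\infty V_*''\,(\phi_*/W)^2\,dz .
$$
On $[2,z_*]$ we have $-W^2h'=d-k^2\int_2^zW^2h=\frac12+O(\alpha^{1/2})$. Hence $h=\frac12+O(\alpha^{1/2})$ and $\phi_*/W=1+O(\alpha^{1/2})$ on $[\alpha^{-1/2},z_*]$. Outside this interval, $\phi_*/W$ is bounded and $\int|V_*''|=O(\alpha^{1/2})$. Since $-\int V_*''=1$, we get $I_*=1+O(\alpha^{1/2})$.

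By \eqref{match}, the equation $R\phi+B e=f$ is solvable exactly when $B=I_*^{-1}\int\phi_*f$. In that case $(1+\lambda)|B|\le C|f|_\cF$, and we may choose $\phi(2)=0$. We take $B=c'$ on the cosine and $B=-\eta^2g'$ on the sine. The bounds above, applied to $f-Be$, complete the proof. \qed

\begin{thebibliography}{99}

\bibitem{AWXY} R. Alexandre, Y.-G. Wang, C.-J. Xu and T. Yang, Well-posedness of the Prandtl equation in Sobolev spaces. \emph{J. Amer. Math. Soc.} 28 (2015), 745--784.

\bibitem{AOT} A. Azouani, E. Olson and E. S. Titi, Continuous data assimilation using general interpolant observables. \emph{J. Nonlinear Sci.} 24 (2014), 277--304.

\bibitem{BB} D. J. Benney and R. F. Bergeron, A new class of nonlinear waves in parallel flows. \emph{Stud. Appl. Math.} 48 (1969), 181--204.

\bibitem{BDG} D. Bian, S. Dai and E. Grenier, Subcritical bifurcations of shear flows. arXiv:2603.06322.

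\bibitem{BG1} D. Bian and E. Grenier, Onset of nonlinear instabilities in monotonic viscous boundary layers. \emph{SIAM J. Math. Anal.} 56 (2024), 3703--3719.

\bibitem{BG2} D. Bian and E. Grenier, Instability of shear layers and Prandtl's boundary layers. arXiv:2401.15679.

\bibitem{BGI} D. Bian, E. Grenier and G. Iooss, Bifurcations of viscous boundary layers in the half space. arXiv:2510.06715.

\bibitem{CWZ} Q. Chen, D. Wu and Z. Zhang, Tollmien--Schlichting waves near neutral stable curve. arXiv:2502.02258.

\bibitem{GMM} D. G\'erard-Varet, Y. Maekawa and N. Masmoudi, Gevrey stability of Prandtl expansions for 2-dimensional Navier--Stokes flows. \emph{Duke Math. J.} 167 (2018), 2531--2631.

\bibitem{GD} M. E. Goldstein and P. A. Durbin, Nonlinear critical layers eliminate the upper branch of spatially growing Tollmien--Schlichting waves. \emph{Phys. Fluids} 29 (1986), 2344--2345.

\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations. \emph{Comm. Pure Appl. Math.} 53 (2000), 1067--1091.

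\bibitem{GGN} E. Grenier, Y. Guo and T. Nguyen, Spectral instability of characteristic boundary layer flows. \emph{Duke Math. J.} 165 (2016), 3085--3146.

\bibitem{GN1} E. Grenier and T. Nguyen, $L^\infty$ instability of Prandtl layers. \emph{Ann. PDE} 5 (2019); arXiv:1803.11024.

\bibitem{GN2} E. Grenier and T. Nguyen, On nonlinear instability of Prandtl's boundary layers: the case of Rayleigh's stable shear flows. arXiv:1706.01282.

\bibitem{Mae} Y. Maekawa, On the inviscid limit problem of the vorticity equations for viscous incompressible flows in the half-plane. \emph{Comm. Pure Appl. Math.} 67 (2014), 1045--1128.

\bibitem{MW} N. Masmoudi and T. K. Wong, Local-in-time existence and uniqueness of solutions to the Prandtl equations by energy methods. \emph{Comm. Pure Appl. Math.} 68 (2015), 1683--1741.

\bibitem{SC} M. Sammartino and R. E. Caflisch, Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space, I and II. \emph{Comm. Math. Phys.} 192 (1998), 433--461 and 463--491.

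\bibitem{SB} F. T. Smith and O. R. Burggraf, On the development of large-sized short-scaled disturbances in boundary layers. \emph{Proc. Roy. Soc. London A} 399 (1985), 25--55.

\bibitem{ZR} V. I. Zhuk and O. S. Ryzhov, Locally inviscid perturbations in a boundary layer with self-induced pressure. \emph{Dokl. Akad. Nauk SSSR} 263 (1982), 56--59.

\end{thebibliography}
\end{document}
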